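# The inverse theorem for directional Gowers norms and the structure of box factors of $\mathbb Z^d$-systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the inverse theorem for the Gowers norm along arbitrary subgroups $H_1,\dots,H_s$ of $\mathbb Z^d$. A function with large norm correlates with a product $\prod_A u_A$, where $u_A$ is a nilsequence of degree at most $|A|-1$ on every coset of $\sum_{i\in A}H_i$. We deduce that every $\mathbb Z^d$-system has an extension in which every box factor is an explicit join of Host–Kra factors of subactions. This gives characteristic factors for all linear and polynomial ergodic averages of commuting transformations.

## 1. Introduction

Let $J=(H_1,\dots,H_s)$ be a tuple of subgroups of $\mathbb Z^d$. For $\emptyset\ne A\subseteq[s]$ put $H_A=\sum_{i\in A}H_i$, and write $\Delta_hf(x)=f(x)\overline{f(x+h)}$. Averaging $\Delta_{h_1}\cdots\Delta_{h_s}f$ over $h_i\in H_i$ defines the *directional Gowers norm*, or *box norm*, along $J$. These norms and their ergodic analogues control multidimensional patterns and multiple ergodic averages of commuting transformations. Their structure theory was known in the following cases.

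* **All $H_i$ equal.** The ergodic theorem is due to Host and Kra [HK]; see also Ziegler [Z] and, for higher rank, Griesmer [Gr]. The finitary theorem is due to Green, Tao and Ziegler [GTZ].
* **Independent $H_i$.** The finitary theorem is elementary. The ergodic theorem, due to Austin [A1] and Host [Ho], holds only after passing to an extension.
* **Three directions in $\mathbb Z^2$.** Austin [A2] found characteristic factors, in an extension, for triple linear averages in general position.
* **Coordinate axes together with copies of $\mathbb Z^d$.** Leng [L] proved the finitary theorem with quasi-polynomial bounds and deduced the ergodic one. Milićević [Mi] had treated the analogue over finite fields.

Leng used his theorem to decompose linear multicorrelation sequences into nilsequences and null sequences. Andreevski and Hernández [AH] have since extended that decomposition to polynomial iterates and nilpotent actions.

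For general $J$, Austin studied the extremal case [A4] and conjectured an ergodic structure theory in terms of pro-nilsystems of subactions [A3, Chapter 6]. Milićević [Mi, §1] formulated an inverse conjecture over finite fields and predicted its nilsequence analogue. To my knowledge, the finitary problem was open even for the directions $(1,0),(0,1),(1,-1)$, which control squares in $\mathbb Z^2$. We treat every $J$.

A *nilsequence of degree $\le k$ and complexity $\le M$* is a function $n\mapsto F(g(n)\Lambda)$. Here $G/\Lambda$ has degree $\le k$ and is among the first $M$ members of a fixed enumeration of filtered nilmanifolds, $g$ is a polynomial sequence adapted to the filtration, and $F$ is $1$-bounded and $M$-Lipschitz. Degree $0$ means constant.

**Theorem A.** Let $H_1,\dots,H_s\le\mathbb Z^d$ and $\delta>0$, and put $D=d+\sum_i\operatorname{rank}H_i$. There is $M$ with the following property. Suppose that $f:\mathbb Z^d\to\mathbb C$ is $1$-bounded, is supported on $[N]^d$, and satisfies
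$$\sum_{x\in\mathbb Z^d}\ \sum_{h_1\in H_1,\dots,h_s\in H_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x)\ge\delta N^D.\tag{1}$$
Then there are functions $u_A$, for $\emptyset\neq A\subseteq[s]$, such that $u_A$ is a nilsequence of degree $\le|A|-1$ and complexity $\le M$ on each coset of $H_A$, and
$$\Big|\mathbb E_{x\in[N]^d}f(x)\prod_A\overline{u_A(x)}\Big|\ge 1/M.$$

For a measure-preserving $\mathbb Z^d$-action on a standard probability space, let $\mathcal Z_J$ be the box factor. Thus the box seminorm $\|f\|_J$ vanishes exactly when $\mathbb E(f|\mathcal Z_J)=0$. Write $\mathcal Z_k(H)$ when $J$ consists of $k+1$ copies of $H$. The factor $\mathcal Z_0(H)$ consists of the $H$-invariant sets. On almost every ergodic component of the $H$-action, $\mathcal Z_k(H)$ is an inverse limit of $k$-step nilsystems [HK, Gr].

**Theorem B.** Every $\mathbb Z^d$-system has an extension, ergodic if the system is, in which
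$$\mathcal Z_J=\bigvee_{\emptyset\ne A\subseteq[s]}\mathcal Z_{|A|-1}(H_A)\tag{2}$$
holds simultaneously for all tuples $J$ of subgroups.

**Corollary C.** In this extension consider $\mathbb E_{n\in[N]}\prod_{j=1}^\ell T^{p_j(n)}f_j$, where $p_0=0,p_1,\dots,p_\ell:\mathbb Z\to\mathbb Z^d$ are polynomials with nonconstant differences. Let $L_{ij}$ be the group of integer vectors proportional to the leading coefficient of $p_j-p_i$.

1. For some $k$ depending only on the polynomials, the $L^2$ limit is unchanged when each $f_j$ is projected onto $\bigvee_{i\ne j}\mathcal Z_k(L_{ij})$.
2. If $p_j(n)=nv_j$, one may project onto $\bigvee_A\mathcal Z_{|A|-1}(\langle v_j-v_i:i\in A\rangle)$, where $\emptyset\ne A\subseteq\{0,\dots,\ell\}\setminus\{j\}$.

This follows at once from Theorem B, because the averages are controlled by the box seminorm of $f_j$ along copies of the $L_{ij}$ [DFKS], and in the linear case along the vectors $v_j-v_i$ [Ho]. The case $d=2$, $\ell=3$ of part 2 recovers the theorem of [A2].

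Our proof gives no bound on $M$, and we do not address the conjecture over finite fields of fixed characteristic.

**Outline.** We work in an ultraproduct and induct on the largest codimension $r$ of the $H_i$. Let $\mathcal S_r$ be generated by the Host–Kra factors of *all* subspaces of codimension $\le r$. Section 3 shows that it suffices to prove $\mathcal Z_J\subseteq\mathcal S_r$. Sections 4–6 show that functions modulo $\mathcal S_r$-measurable functions have no group cohomology. Consequently, a unimodular function whose box derivative is $\mathcal S_r$-measurable is itself $\mathcal S_r$-measurable. Section 7 shows that such functions generate $\mathcal Z_J$.

We use the Dold–Kan and Eilenberg–Zilber theorems and the Kan property of simplicial groups freely; see [We, Chapter 8].

## 2. The ultraproduct setting

Work in an ultrapower. Fix an unlimited prime $p$ and put $\mathbb F={}^*\mathbb Z/p\,{}^*\mathbb Z$, a field of characteristic zero. A *space* is a finite-dimensional rational vector space $V$. Subspaces and linear maps are rational. Points of $V$ and functions on $V$ mean points of $V\otimes\mathbb F$ and Loeb measurable functions on it. Affine maps may have arbitrary constant terms.

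We ignore null sets, use Fubini's theorem for Loeb measures, and take complex functions to be bounded unless stated otherwise. We write $f\in\mathcal A$ if $f$ is $\mathcal A$-measurable. We write $f\perp\mathcal A$ if $\mathbb E(f|\mathcal A)=0$, and otherwise say that $f$ *correlates* with $\mathcal A$. A $\sigma$-algebra is *invariant* if it is preserved by all translations $T^hf(x)=f(x+h)$.

For a tuple $J$ of subspaces put $V^J=V\times\prod_iH_i$. For $\epsilon\in\{0,1\}^s$ put $c_\epsilon(x,h)=x+\sum\epsilon_ih_i$. Define
$$\Delta_Jf(x,h)=\Delta_{h_1}\cdots\Delta_{h_s}f(x),\qquad \|f\|_J^{2^s}=\mathbb E\,\Delta_Jf.$$
The *dual functions* $x\mapsto\mathbb E_h\prod_{\epsilon\neq0}f_\epsilon(c_\epsilon(x,h))$ generate an invariant $\sigma$-algebra $\mathcal Z_J$. Let $\mathcal Z_\emptyset$ be trivial, define $\mathcal Z_k(H)$ as before, and put
$$\mathcal Z_\infty(H)=\bigvee_k\mathcal Z_k(H),\qquad \mathcal S_r(V)=\bigvee_{\operatorname{codim}H\le r}\mathcal Z_\infty(H).$$

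We use the following facts. The first two are standard consequences of the Gowers–Cauchy–Schwarz inequality; see [Ho, TZ].

**(F1)** We have $\|f\|_J=0$ if and only if $f\perp\mathcal Z_J$. Adding or shrinking entries of $J$ enlarges $\mathcal Z_J$. If $\mathcal A$ is invariant, then $\mathbb E(\cdot|\mathcal Z_J)$ preserves $\mathcal A$-measurability, and dual functions of $\mathcal A$-measurable functions span $L^2(\mathcal A\wedge\mathcal Z_J)$. Moreover, $g\in\mathcal A\wedge\mathcal Z_J$ implies $g\circ c_0\in\bigvee_{\epsilon\ne0}c_\epsilon^{-1}\mathcal A$.

**(F2)** For a linear surjection $\pi$ we have $\|f\circ\pi\|_{J}=\|f\|_{\pi J}$. Also $f\in\mathcal Z_J$ implies $f\circ\pi\in\mathcal Z_{\pi^{-1}J}$.

**(F3)** Let $\mathcal Y$ be a join of algebras $\mathcal Z_J$ whose entries lie in $V$. On $V\times P$, conditional expectation onto $\mathcal Y$ is computed on almost every slice $V\times\{t\}$ separately.

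Indeed, slices of dual functions are dual functions. Conversely, if a non-null set of slices correlate with products of dual functions, these products can be chosen internally in $t$. It follows from (F1)–(F3) that $\mathcal S_r$ is preserved by surjective pullbacks and by almost all slices. It is therefore preserved by composition with $x\mapsto Bx+b$, for any linear $B$ and almost every $b$.

**(F4) Concatenation.** $\mathcal Z_{(H_i)_i}\wedge\mathcal Z_{(L_j)_j}\subseteq\mathcal Z_{(H_i+L_j)_{i,j}}$. This is Tao and Ziegler's concatenation theorem for anti-box norms [TZ], in the nonstandard form in which they prove it.

**(F5) The classical inverse theorem** [GTZ]. Let $[x]\in[0,p)^n$ represent $x\in\mathbb F^n$. For $k\ge1$, the algebra $\mathcal Z_k(\mathbb Q^n)$ is generated by the standard parts of the functions $\chi([x])$, where $\chi$ is a nilsequence of degree $\le k$ and standard complexity.

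The case $n>1$ follows from $n=1$ by a Freiman embedding. Cutoffs of $[x]/p$ to polytopes are $\mathcal Z_1$-measurable, so nilsequences evaluated at representatives of affine forms are also $\mathcal Z_k$-measurable.

**Theorem 2.1.** Identity (2) holds for every tuple of subspaces of every space.

The inclusion $\supseteq$ follows from (F1). Let $\mathrm P(r)$ be the theorem for tuples whose entries all have codimension $\le r$. The statement $\mathrm P(0)$ is trivial. **In Sections 3–7 we fix $r\geq1$, assume $\mathrm P(r-1)$, and prove $\mathrm P(r)$.**

## 3. Functions that already lie in $\mathcal S_r$

A *$k$-character* on a space $H$ is a $\mathcal Z_k(H)$-measurable unit column vector $\chi$ such that $(T^h\chi)\chi^*\in\mathcal Z_{k-1}(H)$ for every $h$. Two such are *equivalent* if $\chi'\chi^*\in\mathcal Z_{k-1}(H)$. Equivalent characters generate the same algebra over $\mathcal Z_{k-1}(H)$. The classes form an abelian group under tensor product.

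For $k\ge2$, let $\psi$ be a multilinear nilcharacter on ${}^*\mathbb Z^k$ in the sense of [GTZ]. For $k=1$, let $\psi$ be an internal character of $\mathbb F$. Given affine forms $\ell_j$ on $H$, consider the function $\psi([\ell_1],\dots,[\ell_k])$. By (F5) and the calculus of nilcharacters in [GTZ, §13 and Appendix E] (see also [LSS, Appendix C]), the following hold.

* **(M1)** These functions generate $\mathcal Z_k(H)$ over $\mathcal Z_{k-1}(H)$. Linear forms suffice. This combines splitting, vertical Fourier expansion and multilinearisation.
* **(M2)** Each is a $k$-character. Its class depends only on the linear parts of the $\ell_j$, and additively on each of them.
* **(M3)** If at most $m$ of the $\ell_j$ vary along a subspace $L$, the function lies in $\mathcal Z_m(L)$.

By (F3), the same notions apply to internal families depending on a parameter.

**Lemma 3.1.** Let $H\le V$ have codimension $\le r$, and let $J$ be a possibly empty tuple of subspaces of $H$. Put $\mathcal W=\bigvee_{J'}\mathcal Z_{J\cup J'}$, where $J'$ ranges over tuples of subspaces not contained in $H$. Put
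$$\mathcal P_H=\bigvee_{H'\supsetneq H}\mathcal Z_\infty(H'),\qquad \mathcal D=\mathcal P_H\vee\bigvee_A\big(\mathcal Z_{|A|-1}(H_A)\wedge\mathcal Z_\infty(H)\big).$$
Then $\mathcal Z_\infty(H)\wedge\mathcal W=\mathcal D$.

*Proof.* The inclusion $\supseteq$ follows from (F1). By (F4) and $\mathrm P(r-1)$, we have $\mathcal Z_k(H)\wedge\mathcal Z_{J'}\subseteq\mathcal P_H$. Together with (F1), this proves the lemma for empty $J$. It also shows, in any space and for any $H$ of codimension $\le r$, that
$$u\in\mathcal Z_\infty(H)\text{ correlates with }\mathcal Z_{J'}\ \Longrightarrow\ u\text{ correlates with }\mathcal P_H.\tag{3}$$

Now let $J$ be nonempty, so that $\mathcal Z_0(H)\subseteq\mathcal D$. Suppose that $0\ne g\in\mathcal Z_\infty(H)\wedge\mathcal W$ and $g\perp\mathcal D$. Choose the least $k$ such that $g$ correlates with $\mathcal Z_k(H)\vee\mathcal D$; then $k\ge1$. After multiplying $g$ by an element of $\mathcal D$, we may assume that $g$ correlates with $\mathcal Z_k(H)$ and
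$$g\perp\mathcal Z_{k-1}(H)\vee\mathcal D.\tag{4}$$

Write $V=H\times P$, with points $(y,t)$. Apply (M1) on the slices, pigeonhole the countably many discrete choices, and choose the rest internally. We obtain a non-null set $P_0\subseteq P$, a function $v\in\mathcal Z_{k-1}(H)$ vanishing off $P_0$, and an entry $\chi_0$ of
$$\chi(y,t)=\bigotimes_\alpha\psi_{\alpha,t}([\ell_{\alpha1}y],\dots,[\ell_{\alpha k}y]),$$
such that $g$ has positive inner product with $v\chi_0$ on each slice $t\in P_0$.

By (M2), the families $\psi_{\alpha,t}$ define a homomorphism $\Psi$ from $\bigoplus_\alpha(H^*)^{\otimes k}$ to classes of $k$-characters along $H$. They do the same for any other space in place of $H$, compatibly with affine substitutions. Let $\tau=(\ell_{\alpha1}\otimes\dots\otimes\ell_{\alpha k})_\alpha$, so that $\chi$ has class $\Psi(\tau)$. Let $X$ be the tensor-valued box derivative of $\chi$ on $V^J=H^J\times P$. Its class is $\Psi(\partial\tau)$, where
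$$\partial=\sum_\epsilon(-1)^{|\epsilon|}(c_\epsilon^*)^{\otimes k}.$$

*Step 1: $X$ is structured on many slices.* Since $g\in\mathcal W$, we have $\|v\chi_0\|_{J\cup J'}>0$ for some $J'$. Hence $\Delta_J(v\chi_0)$ correlates with $\mathcal Z_{J'}$ on $V^J$, and by (3) it correlates with $\mathcal P_{H^J}$. Put $\mathcal A=\mathcal Z_{k-1}(H^J)\vee\mathcal P_{H^J}$ and $X^\flat=\mathbb E(X|\mathcal A)$. Then $X^\flat$ does not vanish identically over $P_0$.

For $h\in H^J$ the matrix $(T^hX)X^*$ is $\mathcal A$-measurable, so $T^hX^\flat=(T^hX)X^*X^\flat$. Taking $h=0$ gives $X^\flat=cX$ with $c=X^*X^\flat$. General $h$ then gives $T^hc=c$, so $c$ depends only on $t$. Therefore $1_{P_1}X\in\mathcal A$ for the non-null set $P_1=P_0\cap\{c\ne0\}$.

*Step 2: splitting $\tau$.* The map $\partial$ commutes with the symmetric group $S_k$. So there is an equivariant $R$ with $\partial R\partial=\partial$. Equivariant maps between $k$th tensor powers are spanned by $k$th powers of linear maps. Hence $R=\sum_jn_j(B_j^*)^{\otimes k}$ with $B_j:H\to H^J$. Rescaling the $B_j$ makes the $n_j$ integers.

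Thus $\Psi(R\partial\tau)$ is represented by a tensor product of the functions $X(B_jy+b,t)$ and their conjugates, for any $b$. For almost every $b$, Step 1 shows that these lie in $\mathcal Z_{k-1}(H)\vee\mathcal P_H$ over $P_1$.

The remainder $\tau-R\partial\tau$ lies in $\ker\partial$. View tensors as multilinear polynomials on $H^k$. Let $I_i$ be the ideal of constant-coefficient differential operators generated by derivatives along $H_i^k$. Then $\ker\partial$ consists of the tensors annihilated by $I_1\cdots I_s$. For ideals generated by linear forms, Conca and Herzog [CH, Lemma 3.2] proved that
$$I_1\cdots I_s=\bigcap_{A\ne\emptyset}\Big(\sum_{i\in A}I_i\Big)^{|A|}.$$
Take annihilators in multidegree $(1,\dots,1)$. It follows that $\ker\partial$ is spanned by pure tensors in which, for some $A$, at most $|A|-1$ factors vary along $H_A$. By (M3), $\Psi(\tau-R\partial\tau)$ has a $\mathcal D$-measurable representative.

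So $1_{P_1}v\chi_0\in\mathcal Z_{k-1}(H)\vee\mathcal D$. This function has positive inner product with $g$, contradicting (4). ∎

**Proposition 3.2.** For every tuple $J$, with no restriction on codimensions,
$$\mathcal S_r\wedge\mathcal Z_J=\bigvee_A\big(\mathcal S_r\wedge\mathcal Z_{|A|-1}(H_A)\big).$$

*Proof.* Call the right side $\mathcal B$; it is contained in the left side. Suppose that $0\neq g\in\mathcal S_r\wedge\mathcal Z_J$ and $g\perp\mathcal B$. Then $\mathbb E\,\bar g\,b\prod_{H\in\mathcal F}u_H\ne0$ for some $b\in\mathcal B$, some finite set $\mathcal F$ of subspaces of codimension $\le r$, and some $u_H\in\mathcal Z_\infty(H)$. Choose these data to minimise, lexicographically, the numbers of members of $\mathcal F$ of codimension $r,r-1,\dots,0$.

The set $\mathcal F$ is nonempty. Take $H\in\mathcal F$ of largest codimension; it contains no other member. Apply Lemma 3.1 to $H$ and the entries of $J$ contained in $H$. The product of all factors other than $u_H$ lies in $\mathcal W$. So we may replace $u_H$ by $\mathbb E(u_H|\mathcal W)$. By (F1) and the lemma, this lies in $\mathcal D\subseteq\mathcal B\vee\mathcal P_H$. Approximating it by sums of products contradicts minimality. ∎

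## 4. Regularising measurable cocycles

A simplicial object $X_\bullet$ has a term $X_\sigma$ for each nonempty finite ordered set $\sigma$, and $X_n=X_{\{0,\dots,n\}}$. Juxtaposition $\rho\sigma$ denotes concatenation of ordered sets. Cochains take values in $\mathbb T=\mathbb R/\mathbb Z$, and $\mathrm d$ is the alternating sum over facets. We write $|a|$ for the distance from $a\in\mathbb T$ to $0$, and $\|\phi\|=\mathbb E|\phi|$.

Let $X_\bullet$ be a simplicial standard Borel space. A *sampling* consists of probability measures $\mu_\sigma$ compatible with faces, and probability measures $\kappa_x^\rho$ on the fibre of $X_{\rho\sigma}\to X_\sigma$ over **every** $x$. The latter must be Borel in $x$ and satisfy the following conditions.

* **(S1)** $\int\kappa^\rho_x\,d\mu_\sigma(x)=\mu_{\rho\sigma}$. Deleting vertices of $\rho$, or some but not all vertices of $\sigma$, carries $\kappa_x^\rho$ to the corresponding measure. Deleting all of $\sigma$ carries it to $\mu_\rho$.
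* **(S2)** Let $z$ be a new first vertex. A sample $\xi$ of $\kappa_x^\rho$ can be extended to a sample of $\kappa_x^{z\rho}$ using an independent uniform seed. For each $\rho'\subseteq\rho$, the face $z\rho'\sigma$ is a Borel function of the seed and of the face $\rho'\sigma$ of $\xi$.

We need three examples.

**(a)** Let $G_\bullet$ be a simplicial group whose terms are all finite, or all connected simply connected nilpotent Lie groups. Assume that $G_1\to G_0^2$ is onto. Let $\Lambda_\bullet$ be a simplicial lattice in $G_\bullet$, and give $N_\bullet=G_\bullet/\Lambda_\bullet$ and its fibres their Haar measures.

Both $G_\bullet$ and $\Lambda_\bullet$ are Kan complexes, so compatible elements on a contractible union of faces extend to the whole simplex. The fibre over $x$ is an orbit of $\ker(G_{\rho\sigma}\to G_\sigma)$. By the extension property these kernels surject onto one another under deletions. They also surject onto $G_\rho$, as one sees by first joining $\rho$ to $\sigma$ by an edge. This gives (S1).

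For (S2), expose the faces $z\rho'\sigma$ in order of dimension. By the extension property for $G_\bullet$, the conditional law of each new face is invariant under all group elements that are trivial on its proper faces containing $\sigma$. By the extension property for $\Lambda_\bullet$, this group is transitive on the possible values. So the law depends only on those proper faces.

**(b)** Countable inverse limits of examples (a) along surjective homomorphisms carry samplings. Such homomorphisms are Kan fibrations, so they are surjective on all the kernels just used.

**(c)** Let $N_\bullet$ carry a sampling. Let $U_\sigma$ be the space of labellings of the nonempty faces of $\sigma$ by elements of $[0,1]$, with degenerate faces labelled $0$. Suppose we are given Borel kernels $q_n$ that sample the label of an $n$-face from its $N_n$-coordinate and the labels of its proper faces. Then $N_\bullet\times U_\bullet$ carries a sampling: first sample in $N_\bullet$, then label the new faces in order of dimension, using independent seeds.

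The next lemma is a simplicial form of the regularisation of group cocycles in [AM].

**Lemma 4.1.** For $m\ge1$ there are $C_m,c_m>0$ with the following property. Let $X_\bullet$ carry a sampling, and let $\omega:X_m\to\mathbb T$ satisfy $\mathrm d\omega=0$ almost everywhere.

1. We have $\omega=\omega^*+\mathrm d\beta$ almost everywhere, where $\omega^*$ is Borel, $\mathrm d\omega^*=0$ everywhere, and $\sup|\omega^*|+\|\beta\|\le C_m\|\omega\|$.
2. If $\|\omega\|\le c_m$, then $\omega=\mathrm d\beta$ almost everywhere for some $\beta$ with $\|\beta\|\le C_m\|\omega\|$.

*Proof.* Fix an ordered set $\Sigma$ of $4m+4$ auxiliary vertices. For $a,b\ge-1$, not both $-1$, let $C^{a,b}$ consist of families $(\phi_\rho)$ of Borel functions on $X_{\rho\{0,\dots,b\}}$, indexed by $\rho\subseteq\Sigma$ with $|\rho|=a+1$. For $b\geq0$, identify families that agree $\kappa_x^\rho$-almost everywhere for every $x\in X_b$, and put $\|\phi\|_x=\sum_\rho\int|\phi_\rho|\,d\kappa_x^\rho$. For $b=-1$ use $\mu_\rho$ instead. By (S1) there are commuting coboundaries $\delta$, in the auxiliary vertices, and $\mathrm d$, in the others. The map $\delta$ is injective on $C^{-1,b}$.

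*Claim.* If $a,b\ge0$ and $\delta\phi=0$, then after deleting the first vertex $z$ of $\Sigma$ we have $\phi=\delta\psi$, with $\|\psi\|_x\le\|\phi\|_x$ for all $x$.

To see this, fix a seed in (S2) and put $\psi_\rho=\phi_{z\rho}$. For each $x$, almost every seed gives $\delta\psi=\phi$, and the mean of $\|\psi\|_x$ over seeds is at most $\|\phi\|_x$. So the good seeds form a Borel set whose sections have positive measure. We may choose a good seed as a Borel function of $x$ [K, 18.7]. This proves the claim.

Let $\phi^{m,-1}$ equal $\omega$ on each $\rho$. Use the claim to solve $\delta\phi^{a-1,b+1}=\mathrm d\phi^{a,b}$ successively. We arrive at $\phi^{-1,m}$, with $\mathrm d\phi^{-1,m}=0$ everywhere. By the last part of (S1), $\|\mathrm d\phi^{m,-1}\|_x=O_m(\|\omega\|)$ for every $x$. Hence $\sup|\phi^{-1,m}|=O_m(\|\omega\|)$.

With suitable signs, the families $\pm\omega\in C^{a,b}$, for $a+b=m-1$, solve the same equations for almost every $x$. Let $e^{a,b}$ be the differences of the two solutions. Then $\delta e^{m-1,0}=0$. Apply the claim for almost every $x$ to write successively
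$$e^{m-1,0}=\delta\psi^{m-2,0},\qquad e^{a,b}-\mathrm d\psi^{a,b-1}=\delta\psi^{a-1,b}\quad(a\geq0,\ b\geq1).$$
At the end, $e^{-1,m}=\mathrm d\psi^{-1,m-1}$ and $\|\psi^{-1,m-1}\|=O_m(\|\omega\|)$. This proves part 1.

If $\|\omega\|$ is small, the small real lift $\tilde\omega$ of $\omega^*$ is a real cocycle. By (S1) it is the coboundary of $x\mapsto\int\tilde\omega\,d\kappa_x^{z}$. This proves part 2. ∎

## 5. Cocycles measurable with respect to nilsequences

Let $K\le W$ be spaces and put $E_\sigma=W^\sigma/K$, with $K$ embedded diagonally. A lattice $W_{\mathbb Z}$ in $W$ gives lattices $L_\sigma=W_{\mathbb Z}^\sigma/(K\cap W_{\mathbb Z})$. The points of $E_\sigma$ are then ${}^*L_\sigma/p\,{}^*L_\sigma$. Let $F(V)$ be the group of measurable $\mathbb T$-valued functions on $V$. Let $\mathcal N(V)$ be the subgroup of $\mathcal Z_\infty(V)$-measurable ones, which we call *nil-measurable*.

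A *polynomial orbit* in a nilmanifold $G/\Lambda$ is a map $x\mapsto\gamma([x])\,{}^*\Lambda$, where $\gamma$ is polynomial of standard degree with coefficients in ${}^*\mathbb R$. It is *periodic* if $\gamma(x)\,{}^*\Lambda$ depends only on $x$ modulo $p$. By (F5), standard parts of polynomial orbits generate $\mathcal Z_\infty$.

A *nil model* is a simplicial nilmanifold $N_\bullet$ as in example (a), with an internal simplicial map $\pi:E_\bullet\to{}^*N_\bullet$. We require each $\pi_n$ to be a periodic polynomial orbit whose standard part carries Loeb measure to Haar measure.

**Lemma 5.1.** Any countable family of nil-measurable functions on the spaces $E_n$ is measurable with respect to an inverse limit of nil models, as in example (b).

*Proof.* First, periodic orbits suffice, by a construction of Manners [Ma]. Given $\gamma$, adapted to a rational filtration, use the nilmanifold
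$$(\mathbb R^n\ltimes\operatorname{poly}(\mathbb R^n,G))/(\mathbb Z^n\ltimes\operatorname{poly}(\mathbb Z^n,\Lambda)).$$
In it, $(v,q)$ is identified with $(v+l,q(\cdot+l))$ for $l\in\mathbb Z^n$. The orbit $x\mapsto(x/p,\gamma(x+p\,\cdot))$ is periodic. Evaluating $q(0)$ recovers the original orbit, continuously away from the walls $v_i\in\mathbb Z$, whose preimage is null.

Next consider a periodic orbit of degree $k$. After a bounded left translation and a right translation by ${}^*\Lambda$, we may assume $\gamma(0)=1$. We claim that it is a polynomial orbit in a connected subnilmanifold through the origin, in which it equidistributes.

If it does not equidistribute in $G/\Lambda$, apply [GT, Theorem 8.6] on a cube of side $p^{k+1}$. There is a standard nonzero horizontal character $\eta$ such that the nonconstant binomial coefficients of $\eta\circ\gamma$ are $O(p^{-k-1})$ modulo $1$. Let $\eta_0$ be the primitive character of which $\eta$ is a multiple. By periodicity, the coefficients of $\eta_0\circ\gamma$ lie in $p^{-k}\,{}^*\mathbb Z$. Since $p$ is an unlimited prime, they must be integers. Choose $\lambda\in\Lambda$ with $\eta_0(\lambda)=1$, and replace $\gamma$ by $\gamma\lambda^{-\eta_0\circ\gamma}$. This takes values in $\ker\eta_0$, and the claim follows by induction on dimension.

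Finally, given finitely many such orbits $\pi^a$ on $E_{n_a}$, send $x\in E_n$ to the tuple of all $\pi^a(\theta^*x)$, where $\theta:\{0,\dots,n_a\}\to\{0,\dots,n\}$ is monotone. This is a simplicial map into a simplicial product of nilmanifolds. By the claim, the standard part of its image is a simplicial nilmanifold, and the map equidistributes in it. Since $E_1\to E_0^2$ is onto, this is a nil model. Adding orbits one at a time gives the inverse limit. ∎

**Proposition 5.2.** If $\lambda\in F(E_q)$ and $\mathrm d\lambda\in\mathcal N(E_{q+1})$, then $\lambda\in\mathcal N(E_q)+\mathrm dF(E_{q-1})$. For $q=0$ the last term is omitted.

*Proof.* **Step 1: reduction to one model.** By Lemma 5.1, $\omega=\mathrm d\lambda$ is an almost everywhere cocycle on an inverse limit of nil models. Approximate it closely by a function $\omega'$ on a single model. By Lemma 4.1(2), $\mathrm d\omega'=\mathrm d\beta$ for a small $\beta$ on that model. The small cocycle $\omega-(\omega'-\beta)$ is a coboundary on the inverse limit. Now apply Lemma 4.1(1) to $\omega'-\beta$.

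After changing $\lambda$ by a nil-measurable function, we may therefore assume that $\omega=\Omega\circ\operatorname{st}\pi$. Here $\Omega$ is a Borel function on a single model $N_\bullet=G_\bullet/\Lambda_\bullet$, and $\mathrm d\Omega=0$ everywhere.

For a simplicial group $\Gamma_\bullet$ and compatible modules $M_n$, let $\mathbb H(\Gamma,M)$ be the cohomology of the double complex of group cochains $C^b(\Gamma_n,M_n)$. Write $\operatorname{Bor}$ for everywhere defined Borel $\mathbb T$-valued functions, and $\operatorname{Pol}$ for real polynomials modulo $1$. The module $\operatorname{Bor}(G_n)$ is coinduced for $\Lambda_n$, so $H(\operatorname{Bor}(N_\bullet))=\mathbb H(\Lambda,\operatorname{Bor}(G))$.

**Step 2: the map $\mathbb H(\Lambda,\operatorname{Pol}(G))\to\mathbb H(\Lambda,\operatorname{Bor}(G))$ is bijective.** It suffices to compare the two complexes for each fixed $b$. Identify $G_\bullet$ with its simplicial Lie algebra by the logarithm. This simplicial vector space has $\pi_0=0$. By Dold–Kan it is linearly homotopy equivalent to the diagonal of $(n,c)\mapsto\mathfrak h_n^c$, the nerve of some simplicial vector space $\mathfrak h_\bullet$ with finite-dimensional terms.

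By Eilenberg–Zilber we may now fix $n$ and vary $c$. We are left with a product, indexed by $\Lambda_n^b$, of inclusions of polynomial into Borel group cochains of a group $\mathbb R^e$. These induce isomorphisms. Indeed, in positive degrees the Borel cohomology of $\mathbb R^e$ vanishes with coefficients in $\mathbb Z$, and is given by the alternating forms with coefficients in $\mathbb R$ [Wi, AM]. Polynomial cochains give the same groups.

**Step 3: an intermediate module.** Put
$$D_n=\{(x,g)\in{}^*L_n\times{}^*G_n:\ g\,{}^*\Lambda_n=\pi_n(x)\},\qquad\Gamma_n=pL_n\times\Lambda_n.$$
The group $\Gamma_n$ acts on $D_n$ on the right. If $\gamma_n$ is a polynomial lift of $\pi_n$, then writing $g=\gamma_n(x)\ell$ identifies $D_n$ with ${}^*L_n\times{}^*\Lambda_n$. Let $\mathcal M_n$ consist of the functions $D_n\to{}^*\mathbb T$ given by polynomials in $(x,\ell)$ of standard degree with coefficients in ${}^*\mathbb R$. The action and the face maps are polynomial in these coordinates. So the $\mathcal M_n$ are compatible modules, and pullback maps $\operatorname{Pol}(G_n)$ into $\mathcal M_n$.

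Let $D_n^{\rm fin}$ be the part of $D_n$ where $x/p$ and $g$ are bounded. Fundamental domains identify it with $E_n\times\Gamma_n$. By equidistribution their boundaries have null preimage. Hence the face maps move between the sheets $E_n\times\{\cdot\}$ in a nil-measurable way. The functions that are nil-measurable on each sheet therefore form compatible coinduced modules, with invariants $\mathcal N(E_n)$.

The standard part of any $P\in\mathcal M_n$ is such a function. To see this, let $\mathcal R$ be the space of real polynomials on $G_n$ of sufficiently large bounded weighted degree. Let $\mathcal R_{\mathbb Z}$ be the lattice of those that are integer-valued on $\Lambda_n$. Left translation acts unipotently on $\mathcal R$, and $x\mapsto(\gamma_n(x),P(x,\cdot))$ is a polynomial orbit in the nilmanifold
$$(G_n\ltimes\mathcal R)/(\Lambda_n\ltimes\mathcal R_{\mathbb Z}),\qquad\text{in which }(g,Q)\sim(g\ell,Q(\ell\,\cdot)).$$
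On a given sheet, $P$ is obtained by moving $g$ to the fundamental domain and evaluating $Q$ at a fixed element of $\Lambda_n$. This operation is continuous away from the null boundary.

We obtain a map
$$\Theta:\mathbb H(\Gamma,\mathcal M)\to H(\mathcal N(E_\bullet)).$$
Pullback of $\operatorname{Pol}(G_n)$ to $D_n^{\rm fin}$ factors through both $\mathcal M_n$ and $\operatorname{Bor}(G_n)$. So by Step 2, the class of $\omega$ lies in the image of $\Theta$.

**Step 4: the composite $\mathbb H(\Gamma,\mathcal M)\to H(F(E_\bullet))$ is bijective in positive degrees.** We make four comparisons.

(i) We have $H^j(\Lambda_n,\mathcal M_n)=0$ for $j>0$. Indeed, differencing in the last, central, Mal'cev coordinate is surjective on polynomials, and its kernel consists of the polynomials in the remaining coordinates. Induct on the rank, using the Hochschild–Serre spectral sequence. Thus $\mathbb H(\Gamma,\mathcal M)=\mathbb H(pL,\operatorname{Pol}({}^*L))$, where the coefficients of the polynomials now lie in ${}^*\mathbb R$.

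(ii) Polynomial cochains compute the cohomology of $\mathbb Z^e$ with trivial coefficients, and hence with locally unipotent coefficients. So we may use the double complex $\operatorname{Pol}((p\,{}^*L_n)^b\times{}^*L_n)$.

(iii) Include this in the double complex of all internal functions on the same sets. For fixed $b$, the simplicial lattice $L_\bullet^{b+1}$ is linearly homotopy equivalent to the nerve of $\mathbb Z^e$, where $e=(b+1)\dim K$. Polynomial and internal cochains both give $\operatorname{Hom}(\bigwedge^*\mathbb Z^e,{}^*\mathbb T)$. So the inclusion is an isomorphism on cohomology. For fixed $n$ the internal module is coinduced. The internal double complex therefore computes the cohomology of internal cochains on $E_\bullet$.

(iv) Taking standard parts maps internal cochains onto $F(E_\bullet)$. The kernel consists of the cochains of infinitesimal norm. It has no cohomology in positive degrees, by Lemma 4.1(2) for the finite simplicial groups $L_\bullet/pL_\bullet$ and transfer.

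All these maps commute with restriction to $D^{\rm fin}_\bullet$ followed by taking standard parts. This proves Step 4.

**Conclusion.** Write $[\omega]=\Theta(a)$. Since $\omega=\mathrm d\lambda$, the image of $a$ in $H^{q+1}(F(E_\bullet))$ vanishes. By Step 4, $a=0$. So $\omega=\mathrm d\nu$ with $\nu$ nil-measurable. The cocycle $\lambda-\nu$ is constant if $q=0$. If $q>0$, it is cohomologous to a nil-measurable cocycle by the surjectivity in Step 4. ∎

## 6. Vanishing of cohomology modulo $\mathcal S_r$

Let $Q(V)$ be the quotient of $F(V)$ by its $\mathcal S_r$-measurable elements. A linear map $W\to V$, $w\mapsto\bar w$, gives the simplicial space $(V\times W^{n+1})/W$, where $W$ is embedded by $w\mapsto(-\bar w,w,\dots,w)$. Applying $Q$ gives the *bar complex*
$$Q(V)\to Q(V\times W)\to Q(V\times W^2)\to\cdots.$$

**Proposition 6.1.** If the image of $W$ has codimension $\le r$, the bar complex has zero cohomology in every degree, including degree $0$.

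*Proof.* Let $K$ be the kernel and $P$ a complement to the image. The simplicial space is then $P\times E_\bullet$. Since $\dim P\le r$, we have $\mathcal Z_\infty(E_\sigma)\subseteq\mathcal S_r(P\times E_\sigma)$. Let $\lambda\in F(P\times E_q)$ with $\omega=\mathrm d\lambda\in\mathcal S_r$. We must show that $\lambda$ is a coboundary plus an $\mathcal S_r$-measurable function.

**Step 1: a uniformity statement.** For $j\in\sigma$, let $W_j\le E_\sigma$ be the image of the $j$th copy of $W$. Let $J_{\sigma,k}$ consist of the $W_j$ and $k$ copies of $E_\sigma$. Put
$$\mathcal B_\sigma=\mathcal Z_\infty(E_\sigma)\vee\bigvee_{\emptyset\ne\rho\subsetneq\sigma}\mathcal S_r(P\times E_\rho).$$
We claim that
$$u\in\mathcal S_r(P\times E_\sigma),\quad u\perp\mathcal B_\sigma\quad\Longrightarrow\quad\|u\|_{J_{\sigma,k}}=0\ \text{ for all }k.\tag{5}$$

By (F1) it suffices to show that $\mathcal S_r\wedge\mathcal Z_{J_{\sigma,k}}\subseteq\mathcal B_\sigma$. Apply Proposition 3.2. The terms with $H_A=E_\sigma$ lie in $\mathcal Z_\infty(E_\sigma)$. Every other term comes from a proper subfamily $(W_j)_{j\in A}$, which is linearly independent. For such a family,
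$$\mathcal S_r\wedge\mathcal Z_{(W_j)_{j\in A}}=\bigvee_{j\in A}\big(\mathcal S_r\wedge\mathcal Z_0(W_j)\big)\subseteq\mathcal B_\sigma.$$
Indeed, suppose $g\in\mathcal S_r$ has positive box norm in independent directions. Fix the coordinates of the far vertex in those directions. Then $g$ correlates with a product of slices of itself and its conjugate, each in $\mathcal S_r$ and invariant under some $W_j$. This proves (5).

**Step 2: representing $\omega$ by a sampling.** We use a representation in the style of Aldous and Hoover. Put $m=q+1$. We construct $\mathcal S_r$-measurable labels $w_n:P\times E_n\to[0,1]$ by downward induction. Put $w_n=0$ for $n>m$, and let $w_m$ encode $\omega$.

Given $w_n$, its conditional law over $\mathcal B_n$ depends on only countably many functions. Encode those from $\mathcal Z_\infty(E_n)$ by a single function $y_n$, and those from facets by a single function $w_{n-1}$. The conditional law is then a Borel function of $y_n$ and of the values of $w_{n-1}$ on the facets.

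Fix a typical $t\in P$. By (F3) and Lemma 5.1, the slices $y_n(t,\cdot)$ factor through an inverse limit $N_\bullet$ of nil models. The conditional laws give kernels $q_n$, and hence a sampling on $N_\bullet\times U_\bullet$ as in example (c). Let $\Pi:E_\sigma\to N_\sigma\times U_\sigma$ record $\operatorname{st}\pi$ and the labels of all faces. It commutes with face maps. We claim that it carries Loeb measure to $\mu_\sigma$.

To see this, expose $\operatorname{st}\pi$ first, and then the labels in order of dimension. When we reach a face $\alpha$, each earlier face omits a vertex $j\in\alpha$, so its label is $W_j$-invariant. Everything exposed so far is therefore measurable with respect to the box factors along $(W_j)_{j\in\alpha}$ and copies of $E_\sigma$. Let $\varphi$ range over a countable dense set of continuous functions. By (5) and (F2), for almost every $t$ the functions $\varphi(w_\alpha)-\mathbb E(\varphi(w_\alpha)|\mathcal B_\alpha)$ are orthogonal to these factors on the slice. So the new label has the prescribed conditional law.

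**Step 3: solving on one slice.** We now have $\omega(t,\cdot)=\Omega\circ\Pi$ for an almost everywhere cocycle $\Omega$ on $N_\bullet\times U_\bullet$. By Lemma 4.1, $\Omega$ is cohomologous to a Borel function $\Omega^*(y,w)$ that is a cocycle everywhere.

There is a simplicial contraction $U_\bullet\times\Delta^1\to U_\bullet$: keep the label of a face if that face lies over the vertex $0$ of $\Delta^1$, and replace it by $0$ otherwise. The associated prism operator shows that $\Omega^*(y,w)-\Omega^*(y,0)$ is a Borel coboundary. Hence $\mathrm d(\lambda(t,\cdot)-\beta\circ\Pi)$ is nil-measurable for some Borel $\beta$. By Proposition 5.2,
$$\lambda(t,\cdot)=\mathrm d\zeta_t+\nu_t,\tag{6}$$
where $\nu_t$ is measurable with respect to $\mathcal Z_\infty(E_q)$ and the labels.

**Step 4: assembling the slices.** Fix internal representatives of $\lambda$ and the labels. By (6), almost every $t$ has a *witness*: a sequence of internal pairs $(\zeta_j,b_j)_{j\geq1}$ with
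$$\|\zeta_j-\zeta_{j+1}\|<2^{-j},\qquad\big\|e^{2\pi i(\lambda(t,\cdot)-\mathrm d\zeta_j)}-b_j\big\|_1<2^{-j}.$$
Here $b_j$ is a finite linear combination of nilsequences multiplied by monomials in the labels. Say that $b_j$ has size $\le M$ if the number of terms and all coefficients, degrees and complexities are at most $M$.

Fix $\varepsilon>0$. Outer measure is continuous along increasing unions. So we can choose $M_1,M_2,\dots$ successively such that, for each $n$, the set of $t$ having a witness with first $n$ sizes at most $M_1,\dots,M_n$ has outer measure $>1-\varepsilon$. The existence of such an initial segment of length $n$ is an internal condition on $t$. By countable saturation, there are an internal set $P_0$ of measure $\ge1-\varepsilon$ and witnesses for all $t\in P_0$ whose terms are internal in $t$ and have sizes at most $M_j$.

Over $P_0$ the $\zeta_j$ converge to some $\zeta$. Each $b_j$ is $\mathcal S_r$-measurable by (F3), and hence so is $\lambda-\mathrm d\zeta$. Let $\varepsilon\to0$ and patch over a countable partition of $P$. ∎

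**Proposition 6.2.** Suppose that all $H_i$ have codimension $\le r$. If $|\phi|=1$ and $\Delta_J\phi\in\mathcal S_r(V^J)$, then $\phi\in\mathcal S_r(V)$.

*Proof.* For $A\subseteq[s]$, let $C_A$ be the total complex of the multiple bar complex $Q(V\times\prod_{i\in A}H_i^{n_i})$, with $n_i\ge0$ and commuting differentials $\mathrm d_i$. We first show that $C_A$ is acyclic when $A\ne\emptyset$.

Put $W=\prod_{i\in A}H_i$ and consider
$$Q\Big(\big(V\times W^{n+1}\times\prod_{i\in A}H_i^{n_i+1}\big)/W\Big),\qquad n,n_i\ge-1,$$
with $W$ embedded diagonally as above. Every augmented complex of the form
$$0\to Q(P)\to Q(P\times L)\to Q(P\times L^2)\to\cdots$$
is exact, as one sees by fixing a typical value of the first $L$-coordinate. If $n\ge0$, normalise the first $W$-coordinate to zero; each $n_i$-direction then has this form. If all $n_i\ge0$, normalise the first $H_i$-coordinates to zero; the $n$-direction then has this form. So $C_A$ has the same cohomology as the bar complex of $W\to V$, which vanishes by Proposition 6.1.

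Let $C_A^+$ be the part of $C_A$ with all $n_i\ge1$, and put $\mathrm d_A=\prod_{i\in A}\mathrm d_i$. We claim that $\mathrm d_A$ is a quasi-isomorphism from $Q(V)$, placed in degree $|A|$, to $C_A^+$. This is trivial for $A=\emptyset$.

For $A\ne\emptyset$, form the acyclic complex with a copy of $Q(V)$ at each $B\subseteq A$ and identity maps along the edges of this cube. The maps $\mathrm d_B$ give a chain map from it to $C_A$. Filter both complexes by the number of nonzero indices. The induced maps on the graded pieces are the maps $\mathrm d_B:Q(V)\to C_B^+$. By induction they are quasi-isomorphisms for $B\ne A$. Both total complexes are acyclic, so the same holds for $B=A$.

In particular $\mathrm d_{[s]}:Q(V)\to Q(V^J)$ is injective. Up to sign, this map is the box derivative written additively. ∎

## 7. Proof of Theorem 2.1

We prove $\mathrm P(r)$ by induction on $s$. The case $s=1$ is trivial. By (F3) we may assume $\sum_iH_i=V$. Put
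$$\mathcal Y=\bigvee_i\mathcal Z_{J\setminus i},$$
where $J\setminus i$ omits the $i$th entry. By induction $\mathcal Y\subseteq\mathcal S_r$. The next lemma and Proposition 6.2 give $\mathcal Z_J\subseteq\mathcal S_r$. Proposition 3.2 then gives (2), completing the proof.

The lemma adapts the Mackey theory and the edge-commutator argument of Host and Kra [HK].

**Lemma 7.1.** If $s\ge2$ and $\sum_iH_i=V$, then $\mathcal Z_J$ is generated over $\mathcal Y$ by unimodular functions $\phi$ with $\Delta_J\phi\in\bigvee_\epsilon c_\epsilon^{-1}\mathcal Y$.

*Proof.* **Step 1: finite-rank modules.** Let $f$ be a dual function formed from functions $f_\epsilon\in\mathcal Z_J$, and let $g$ be the function at the vertex adjacent to $0$ in direction $i$. For $h\in H_i$, the substitution $h_i\mapsto h_i-h$ gives
$$T^hf=\mathbb E_{h_i\in H_i}\,m_{h,h_i}T^{h_i}g,$$
where the $m_{h,h_i}$ are uniformly bounded dual functions for $J\setminus i$.

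Sample finitely many values of $h_i$. This shows that for each $f\in L^2(\mathcal Z_J)$ and $\varepsilon>0$ there are bounded $g_1,\dots,g_n\in\mathcal Z_J$ with the following property. For all $h\in H_i$ outside a set of measure $\varepsilon$, the function $T^hf$ is within $\varepsilon$ in $L^2$ of some $\sum_jm_jg_j$ with $m_j\in\mathcal Y$ and $|m_j|\le1$.

Apply this again to the $g_j$. Two subsets of $H_i$ of measure $>1/2$ have sum $H_i$, so the exceptional set can be removed. Repeating for each $i$ gives the same property for all $h\in V$.

We now use the Furstenberg–Zimmer dichotomy, which holds for arbitrary groups and probability spaces [EHK, Ja]. If $f$ is orthogonal to all finite-rank invariant $L^\infty(\mathcal Y)$-submodules of $L^2(\mathcal Z_J)$, then some $h$ makes all the $\mathbb E(\bar g_jT^hf|\mathcal Y)$ arbitrarily small. The property above then forces $f=0$. So these submodules span $L^2(\mathcal Z_J)$. By ergodicity each has a relatively orthonormal frame $e=(e_1,\dots,e_n)^{\mathsf T}$, and $T^he=A_he$ with $A_h$ a unitary $\mathcal Y$-measurable matrix.

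**Step 2: a compact group.** By (F3), $A_h=\mathbb E((T^he)e^*|\mathcal Y)$ has a jointly measurable version $A(x,h)$. For a typical $x_0$ put $\Phi(x)=A(x_0,x-x_0)$. The cocycle identity gives $T^h\Phi=A_h\Phi$ for almost all $h$. Such $h$ form a group, so this holds for all $h$. Hence $\Phi^{-1}e$ is constant, and $e$ is measurable with respect to the invariant algebra $\mathcal X=\mathcal Y\vee\sigma(\Phi)$.

Let $\nu_x$ be the conditional law of $\Phi$ over $\mathcal Y$. The measure $\Phi(x)^{-1}\nu_x$ is a translation-invariant function of $x$, so it equals a constant $\nu$. Conditioning the identity $\nu_x=\Phi(x)\nu$ on $\mathcal Y$ gives $u\nu=\nu$ for $\nu$-almost every $u$. So $\nu$ is the Haar measure of a compact group $U$.

The substitutions $\Phi\mapsto\Phi u$, for $u\in U$, therefore define measure-preserving automorphisms $\theta_u$ of $\mathcal X$. They commute with translations and fix $\mathcal Y$. Their average is $\mathbb E(\cdot|\mathcal Y)$.

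**Step 3: commutators act trivially.** Let $f_\epsilon\in\mathcal X$. The integral $\mathbb E\prod_\epsilon f_\epsilon\circ c_\epsilon$ is unchanged when $\theta_u$ is applied at both ends of an edge of the cube. Indeed, if the edge has direction $i$, fix $h_i$. The integral becomes a box form for $J\setminus i$, with one argument $f_\epsilon T^{h_i}f_{\epsilon'}$ for each edge $(\epsilon,\epsilon')$ in direction $i$. This form depends only on the conditional expectations of its arguments over $\mathcal Y$.

Take the commutator of two such operations, on edges meeting only at $0$. The integral is then unchanged when $\theta=[\theta_u,\theta_v]$ is applied at $0$ alone. Thus $\|\theta f-f\|_J=0$ for all $f\in\mathcal X$. Each $\theta_u$ maps dual functions to dual functions, so it preserves $\mathcal X\wedge\mathcal Z_J$. Hence $U$ acts on $\mathcal X\wedge\mathcal Z_J$ through an abelian quotient.

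This algebra, which contains $e$, is therefore generated by eigenfunctions of $U$. Their moduli are $\mathcal Y$-measurable. Patching normalised translates gives a unimodular eigenfunction $\phi\in\mathcal X\wedge\mathcal Z_J$ for each character that occurs. These functions generate the algebra over $\mathcal Y$.

**Step 4: the box derivative.** By (F1), $\Delta_J\phi\in\bigvee_{\epsilon\ne0}c_\epsilon^{-1}\mathcal X$. The edge operations extend to automorphisms of $\bigvee_\epsilon c_\epsilon^{-1}\mathcal X$, and they fix $\Delta_J\phi$. An alternating product of them along a path from $\epsilon$ to $0$ acts by $\theta_u$ at $\epsilon$ and trivially at every other nonzero vertex. Averaging over $u$ at each $\epsilon\ne0$ gives $\Delta_J\phi\in\bigvee_{\epsilon\ne0}c_\epsilon^{-1}\mathcal Y$. ∎

## 8. Proofs of Theorems A and B

*Proof of Theorem A.* If $s=1$, take $u_{\{1\}}$ to be the phase of the sum of $f$ over each coset. Suppose $s\ge2$.

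Let $\bar H_i=\mathbb QH_i\cap\mathbb Z^d$, and choose $q$ with $q\bar H_i\subseteq H_i$ for all $i$. By the triangle inequality for the box norm, some function $f1_{a+q\mathbb Z^d}$ satisfies (1) with a smaller $\delta$. For this function the sums along the $H_i$ and along the $\bar H_i$ coincide. After Fourier expansion, the cutoff can be absorbed into $u_{[s]}$. So we may assume $H_i=\bar H_i$.

Suppose that no $M$ works, and take an ultraproduct of counterexamples. The parameter $N$ is unlimited, since for bounded $N$ Plancherel's theorem gives correlation with a character. Choose a prime $p\in[CN,2CN]$, with $C$ large in terms of $J$. Then every cube modulo $p$ inside $[N]^d$ is an integer cube along $J$. Also, each coset of $H_A\otimes\mathbb F$ meets $[N]^d$ within a single coset of $\mathbb QH_A\cap\mathbb Z^d$.

By (1), $\|f\|_J>0$ on $\mathbb F^d$. By Theorem 2.1, $\mathbb Ef\prod_A\bar u_A\ne0$ for some $u_A\in\mathcal Z_{|A|-1}(\mathbb QH_A)$. We replace the $u_A$ one at a time. The function $f\prod_{B\ne A}\bar u_B$ has positive $U^{|A|}$ norm on a non-null set of cosets. Apply the classical inverse theorem on these cosets and align the phases. This replaces $u_A$ by an internal function that is a nilsequence of degree $\le|A|-1$ and bounded complexity on each coset, and keeps the correlation nonzero. The result contradicts the choice of the counterexamples. ∎

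*Proof of Theorem B.* We combine a correspondence argument, in the spirit of [L], with Austin's sated extensions [A2]. Write $\mathcal C_J$ for the right side of (2). By monotonicity of the box seminorms, $\mathcal C_J\subseteq\mathcal Z_J$ in every system.

We first show that a $1$-bounded $f$ on $(X,\mu,T)$ with $\|f\|_J>0$ correlates with $\mathcal C_J$ in some extension. Consider the sum in (1) for the function $x\mapsto1_{[N]^d}(x)f(T^xy)$, and integrate over $y$. The result is a weighted sum of cubic correlations of $f$. The weights are asymptotically invariant and have total mass comparable to $N^D$. Cubic averages converge to $\|f\|_J^{2^s}$ along every Følner sequence [BL]. So (1) holds on a set of $y$ of measure $\ge\delta$, for some $\delta>0$ and all large $N$.

Let $\mathcal U_A$ be the space of functions on $\mathbb Z^d$ that are nilsequences of degree $\le|A|-1$ and complexity $\le M$ on each coset of $H_A$. It is compact and invariant under the shift $S$. By Theorem A we can choose $u^y\in\prod_A\mathcal U_A$ measurably in $y$, so that the correlation is real, nonnegative, and bounded below on that set. A subsequence of the measures
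$$\int\mathbb E_{x\in[N]^d}\,\delta_{(T^xy,\,S^xu^y)}\,d\mu(y)$$
converges to an invariant measure on $X\times\prod_A\mathcal U_A$ with first marginal $\mu$. In this extension $f$ has positive inner product with $\prod_Au_A(0)$. If $X$ is ergodic, pass to an ergodic component on which the real part remains positive.

The function $u_A(0)$ lies in $\mathcal Z_{|A|-1}(H_A)$. Indeed, let $g$ be bounded and orthogonal to this factor. The $U^{|A|}$ norms of its $H_A$-orbits on large boxes tend to zero in mean. By the converse to the classical inverse theorem, so do their correlations with the orbits of $u_A(0)$. Thus $g\perp u_A(0)$.

Now build a tower of extensions, using only ergodic extensions if $X$ is ergodic. Each stage treats one tuple $J$ and one function $f$ from a countable dense set of an earlier stage. It passes to an extension in which $\|\mathbb E(f|\mathcal C_J)\|_2$ is nearly maximal. Treat every pair infinitely often, with errors tending to zero. In the inverse limit, no further extension increases $\|\mathbb E(f|\mathcal C_J)\|_2$ for any $f$ and $J$.

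By the first part of the proof, every bounded $f\perp\mathcal C_J$ in this limit has $\|f\|_J=0$. Hence $\mathcal Z_J=\mathcal C_J$. ∎
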